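# Hölder isometric embeddings in linear codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact Riemannian $n$-manifold has a $C^{1,\alpha}$ isometric embedding into $\mathbb R^{2n}$ for every $\alpha<1/2$. For $n\ge3$ the previously known exponents were at most $1/n$. We also prove that for every $\alpha<1$ the ambient dimension $8n/(1-\alpha)$ suffices; the previously known dimensions grew at least quadratically in $n$. The main tool is an approximate diagonalization of the metric defect modulo symmetric gradients.

## 1. Introduction

Let $(M,g)$ be a compact Riemannian $n$-manifold, and let $e$ be the Euclidean metric on $\mathbb R^{n+k}$, $k\ge1$. A $C^1$ map $u:M\to\mathbb R^{n+k}$ is *short* if $u^*e\le g$. The Nash–Kuiper theorem [Na, Ku] states that, for continuous $g$, every short immersion (embedding) is a uniform limit of $C^1$ isometric immersions (embeddings). It is a long-standing problem to determine for which $\alpha$ this remains true in $C^{1,\alpha}$.

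### Previous results

Put $N=n(n+1)/2$. The best known results are the following.

* **Codimension one.** Inauen [In] obtained $\alpha<1/(2n-1)$, improving [CDS, DIS, CHI].
* **Whitney's codimension $k=n\ge3$.** Cao and Székelyhidi [CS3] obtained $\alpha<1/(n+2)$ on compact manifolds. Locally, Zhao [Zh] obtained $\alpha<1/(n+1)$ for even $n$ and $\alpha<1/n$ for odd $n$.
* **General $k$.** Lewicka and Li [LL] obtained $\alpha<1/(1+2N/k)$ on domains.
* **All $\alpha<1$.** Källén [Kä] reached this range in large codimension. On domains, $k=n(n-1)/2+1$ suffices, by Cao, Hirsch, Inauen and Lewicka [CHIL] and Inauen and Lewicka [IL]; the case $n=k=2$ is in [Le2]. For compact manifolds [CHIL] gives $k=(n+1)N-n+1$.

In all these results, an exponent that stays positive as $n\to\infty$ requires $k\gtrsim n^2$. We show that linear codimension is enough, for every exponent below $1$.

### New results

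For $0<\kappa\le2$, write $C^\kappa$ for $C^{0,\kappa}$ if $\kappa\le1$ and for $C^{1,\kappa-1}$ if $\kappa>1$.

**Theorem 1.** *Let $M$ be a compact smooth manifold of dimension $n\ge2$, with or without boundary, and let $g$ be a $C^\kappa$ Riemannian metric on $M$. Let $0<\alpha<\kappa/2$, and assume one of the following:*

*(a) $k\ge n$ and $\alpha<1/2$;*

*(b) $k\ge2Tn$ for an integer $T\ge1$, and $\alpha<T/(T+4)$;*

*(c) $k\ge1$ and $\alpha<1/(1+2\lceil n/k\rceil)$.*

*Then every short immersion (embedding) $M\to\mathbb R^{n+k}$ is a uniform limit of $C^{1,\alpha}$ isometric immersions (embeddings).*

**Corollary 2.** *Let $(M,g)$ be a compact Riemannian $n$-manifold, $n\geq 2$.*

1. *If $g\in C^1$, then for every $\alpha<1/2$ it has a $C^{1,\alpha}$ isometric embedding into $\mathbb R^{2n}$.*
2. *If $g\in C^2$, then for every $\alpha\in(0,1)$ it has a $C^{1,\alpha}$ isometric embedding into a Euclidean space of dimension at most $8n/(1-\alpha)$.*

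*Proof.* By Whitney's theorem [Wh], $M$ embeds smoothly in $\mathbb R^{2n}$, and a rescaling makes the embedding short. Apply (a), or apply (b) with $T=\lfloor4\alpha/(1-\alpha)\rfloor+1$. In the second case $n+2Tn\le n(3+5\alpha)/(1-\alpha)$. ∎

Part (a) improves the known exponent in $\mathbb R^{2n}$ for every $n\ge3$, even locally. Part (c) improves the known exponents for $n\ge4$ and $2\le k<n$. We do not improve [In] in codimension one, and we do not claim that our exponents are optimal.

Corollary 2(2) has no $C^2$ analogue. By the Gauss equation, the curvature tensor at a point is a polynomial in the $kN$ entries of the second fundamental form. Curvature tensors form a space of dimension $n^2(n^2-1)/12$, so a generic smooth metric needs $k\ge n(n-1)/6$.

### Method and credits

Dinew and Myga [DM], following [CS1, DIS], construct very weak solutions of the 2-Hessian equation. They add to the defect an element of the kernel of the linearized scalar curvature, chosen to make the defect diagonal. Then only $n$ corrugations are needed instead of $N$.

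For isometric immersions the available kernel consists only of symmetric gradients. These depend on $n$ functions, too few to remove $n(n-1)/2$ off-diagonal entries when $n\ge4$. We show that the reduction to $n$ terms still holds, with a second-order error, if the $n$ directions may vary from place to place. Modulo symmetric gradients, each term $f\,\xi\otimes\xi$ can be concentrated on thin slabs perpendicular to $\xi$. Slabs in general position overlap at most $n$ at a time, so $n$ normal directions can carry all of them.

To reach the exponent $1/2$, we also concentrate the curvature of each corrugation on thin slabs. The next corrugation in the same normal direction avoids these slabs, which removes the largest interaction error.

The concentrated building blocks are in the spirit of Mikado flows [DS]. Bounding overlaps by general position and colouring is classical in dimension theory and in the embedding theory of Nash and Gromov. We also use Nash's spirals [Na], Lewicka's corrugation identity and multi-round stages [Le1], the model problem of [CHI, IL], and a variant of the adapted subsolutions of [CS2].

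Apart from standard mollification estimates, the proof of Theorem 1 quotes only the Nash–Kuiper theorem.

## 2. Notation and the model problem

All constructions depend on a large integer $\sigma$. For a smooth field $F$, a positive function $A$ and a number $\lambda\ge1$, we write
$$F=O(A;\lambda)\quad\text{if}\quad|\nabla^rF|\le C_rA\lambda^r\ \text{ pointwise, for all }r\ge0 .$$
The constants in a conclusion, and the meaning of "$\sigma$ large", depend only on the constants in the hypotheses and on fixed data. They never depend on $\sigma$, on the weights or frequencies, or on the domain.

Weights multiply under products. If $F=O(A;\lambda)$ and $F\ge A/C$, then $F^\gamma=O(A^\gamma;\lambda)$ for every real $\gamma$. We also write
$$F=O_2(A;\lambda)\quad\text{if}\quad\nabla^rF=O(A\lambda^r;\sigma\lambda)\ \text{ for }r=0,1,2 .$$
This notation obeys the same product rule, and $F=O(A;\lambda)$ implies $F=O_2(A;\lambda)$.

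Let $\xi_1,\dots,\xi_N\in\mathbb Z^n$ be the vectors $e_i$ and $e_i+e_l$, $i<l$. Every symmetric matrix has a unique expansion
$$D=\sum_jf_j(D)\,\xi_j\otimes\xi_j,$$
where the $f_j$ are linear.

For $v:U\to\mathbb R^k$, $w:U\to\mathbb R^n$ and a $k$-tuple $B=(B^s)$ of symmetric matrix fields, put
$$Q_B(v,w)=\nabla v^T\nabla v+\operatorname{sym}\nabla w-2\,v\cdot B .$$
Here and below, such dots denote summation over the $k$ components. Direct differentiation gives
$$Q_B(v+z,\;w+Y-2z\cdot\nabla v)=Q_B(v,w)+Q_0(z,Y)-2z\cdot(B+\nabla^2v).\tag{1}$$

*Model data* consist of an open set $U\subset\mathbb R^n$, a positive function $a$, and smooth symmetric matrix fields $D,B^1,\dots,B^k$ on $U$ with
$$D=O(a^2;1),\qquad f_j(D)\ge a^2/2\ \text{ for all }j,\qquad B=O(a;1).$$

**Definition.** A pair $(p,q)$ of positive numbers is *attainable in codimension $k$* if there is $\omega\in(0,1]$ with the following property. For all model data and all large $\sigma$ there are smooth $v,w$ on $U$ such that, with $\Lambda=\sigma^{p+q}$,
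$$\begin{gathered}v=O(a/\sigma;\Lambda),\qquad\nabla v=O(a;\Lambda),\qquad\nabla^2v=O(a\sigma^q;\Lambda),\\ w=O(a^2/\sigma;\Lambda),\qquad Q_B(v,w)-D=O(a^2\sigma^{-2p-\omega};\Lambda).\end{gathered}\tag{2}$$

**Proposition 3.** *Let $T\ge1$ be an integer and $0<\varepsilon<1$. The following pairs are attainable:*

*(a) $(T-\varepsilon,\;T+1+\varepsilon)$ if $k\ge n$;*

*(b) $(T-\varepsilon,\;4+\varepsilon)$ if $k\ge2Tn$;*

*(c) $(1-\varepsilon,\;2T+\varepsilon)$ if $kT\ge n$.*

**Proposition 4.** *If $(p,q)$ is attainable in codimension $k$, then the conclusion of Theorem 1 holds for $0<\alpha<\min\{p/(p+q),\,\kappa/2\}$.*

Theorem 1 follows by taking $\varepsilon$ small, with $T$ large in case (a) and $T=\lceil n/k\rceil$ in case (c).

## 3. Diagonalization modulo symmetric gradients

Let $\mathbb T=\mathbb R/\mathbb Z$. We call the indices $s=1,\dots,n$ *colours*.

**Lemma 5.** *There are functions $\varphi_{j,s}\in C^\infty(\mathbb T)$, for $1\le j\le N$ and $0\le s\le n$, with $\int\varphi_{j,s}^2=1$, and functions $b_{j,s}\in C^\infty(\mathbb T^n)$, for $1\le j\le N$ and $1\le s\le n$, such that:*

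*(i) $\sum_{s=1}^nb_{j,s}(y)^2=\varphi_{j,0}(\xi_j\cdot y)^2$;*

*(ii) for each colour $s$, the supports of $b_{1,s},\dots,b_{N,s}$ are pairwise disjoint;*

*(iii) $b_{j,s}(y)\,\varphi_{i,s}(\xi_i\cdot y)=0$ for all $i,j$ and every colour $s$.*

*Proof.* Choose $t_{j,s}\in\mathbb T$, for $1\le j\le N$ and $0\le s\le n$, so that no point $y\in\mathbb T^n$ satisfies $n+1$ of the equations $\xi_j\cdot y=t_{j,s}$. Almost every choice works, because a smooth map $\mathbb T^n\to\mathbb T^{n+1}$ has image of measure zero.

By compactness there are open arcs $I'_{j,s}\ni t_{j,s}$ such that no $y$ satisfies $n+1$ of the conditions $\xi_j\cdot y\in I'_{j,s}$. Take closed arcs $I_{j,s}\subset I'_{j,s}$ of positive length, and take $\varphi_{j,s}$ supported in $I_{j,s}$ with $\int\varphi_{j,s}^2=1$. Define the slabs
$$S_{j,s}=\{y:\xi_j\cdot y\in I_{j,s}\}.$$
Choose continuous $\psi_{j,s}:\mathbb T^n\to[0,1]$ that equal $1$ on $S_{j,s}$ and vanish unless $\xi_j\cdot y\in I'_{j,s}$. Then
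$$\sum_{j=1}^N\sum_{s=0}^n\psi_{j,s}\le n.\tag{3}$$

Define continuous functions on $\mathbb T^n$ by $Z_0=0$ and
$$o_s=\max_i\psi_{i,s},\qquad Z_s=\sum_{r=1}^s(1-o_r)\quad(1\le s\le n),\qquad X_j=\frac j{N+1}+\sum_{i<j}\psi_{i,0}.$$
With $\eta=1/(2N+2)$, consider the open sets
$$W_{j,s}=\{o_s<1\}\cap\{Z_{s-1}-\eta<X_j<Z_s+\eta\}.$$

The sets $W_{j,1},\dots,W_{j,n}$ cover $S_{j,0}$. Indeed, on $S_{j,0}$ inequality (3) gives $\sum_{i<j}\psi_{i,0}+\sum_so_s\le n-1$, so $0<X_j<Z_n$. Hence $X_j$ lies in an interval $[Z_{s-1},Z_s]$ of positive length, and positive length means $o_s<1$.

We can therefore choose smooth $\chi_{j,s}$, compactly supported in $W_{j,s}$, with $\sum_s\chi_{j,s}^2=1$ on $S_{j,0}$. Put
$$b_{j,s}(y)=\varphi_{j,0}(\xi_j\cdot y)\,\chi_{j,s}(y).$$
Property (i) is immediate. Property (iii) holds because $o_s=1$ on $S_{i,s}$.

For (ii), suppose that $i<j$ and that a point lies in $S_{i,0}\cap W_{i,s}\cap W_{j,s}$. At that point $\psi_{i,0}=1$, so $X_j-X_i\ge1+2\eta$. But the definition of the sets $W$ gives $X_j-X_i<Z_s-Z_{s-1}+2\eta\le1+2\eta$, a contradiction. ∎

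The next lemma replaces the diagonalization proposition of [DM]. By (ii), the sum in (4) has at most one nonzero term of each colour at each point.

**Lemma 6.** *Let $d$ be a positive function, $\lambda\ge1$ and $\nu=\sigma\lambda$. Suppose that $D=O_2(d^2;\lambda)$ and $f_j(D)\ge d^2/4$ for all $j$. Put*
$$c_{j,s}(x)=f_j(D(x))^{1/2}\,b_{j,s}(\nu x).$$
*Then $c_{j,s}=O(d;\nu)$, and there is a vector field $Y=O(d^2/\nu;\nu)$ with*
$$\sum_{s=1}^n\sum_{j=1}^Nc_{j,s}^2\,\xi_j\otimes\xi_j+\operatorname{sym}\nabla Y-D=O(d^2\sigma^{-2};\nu).\tag{4}$$

*Proof.* Write $f_j=f_j(D)$. The bound on $c_{j,s}$ follows from $f_j=O(d^2;\nu)$ and $f_j\ge d^2/4$.

Let $\Phi_j$ be a periodic solution of $\Phi_j''=\varphi_{j,0}^2-1$, and put $P_j(x)=\nu^{-2}\Phi_j(\nu\xi_j\cdot x)$. Then $P_j=O(\nu^{-2};\nu)$. By (i),
$$\sum_{j,s}c_{j,s}^2\,\xi_j\otimes\xi_j-D=\sum_jf_j\nabla^2P_j .$$
Take $Y=\sum_j(P_j\nabla f_j-f_j\nabla P_j)$, which is $O(d^2/\nu;\nu)$. The left side of (4) then equals $\sum_jP_j\nabla^2f_j$. This is $O(\nu^{-2}d^2\lambda^2;\nu)$. ∎

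We now define corrugation profiles whose second derivatives are concentrated on the slabs in (iii). For $\sigma\ge3$,
$$\int_{\mathbb T}\varphi_{j,s}(\sigma t)^2\cos2\pi t\,dt=0,\qquad\int_{\mathbb T}\varphi_{j,s}(\sigma t)^2\cos^22\pi t\,dt=\tfrac12 .$$
The first identity gives a periodic function $\tilde\gamma$ of mean zero with $\tilde\gamma''=\varphi_{j,s}(\sigma t)^2\cos2\pi t$. The second gives $\|\tilde\gamma'\|_{L^2}\ge1/(4\pi)$, after an integration by parts. Put $\gamma_{j,s}=\tilde\gamma/\|\tilde\gamma'\|_{L^2}$. Then
$$\int(\gamma_{j,s}')^2=1,\qquad\gamma_{j,s}=O_2(1;1),\qquad\gamma_{j,s}''(t)=0\ \text{ whenever }\varphi_{j,s}(\sigma t)=0.\tag{5}$$

**Lemma 7.** *Let $c_{j,s}$ be as in Lemma 6, let $\mu\ge\sigma\nu$, and fix a colour $s$. Put*
$$z^s=\mu^{-1}\sum_jc_{j,s}\,\gamma_{j,s}(\mu\xi_j\cdot x).$$
*Then $z^s=O_2(d/\mu;\mu)$, and there is $Y^s=O(d^2/\mu;\sigma\mu)$ with*
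$$\nabla z^s\otimes\nabla z^s+\operatorname{sym}\nabla Y^s-\sum_jc_{j,s}^2\,\xi_j\otimes\xi_j=O_2(d^2\sigma^{-2};\mu).\tag{6}$$
*Moreover,*
$$\nabla^2z^s=\mu\sum_jc_{j,s}\,\gamma_{j,s}''(\mu\xi_j\cdot x)\,\xi_j\otimes\xi_j+O(d\nu;\sigma\mu).\tag{7}$$

*Proof.* By (ii) the summands have disjoint supports, so it suffices to treat one of them. We drop the indices.

Let $\Phi$ be the periodic solution of $\Phi''=(\gamma')^2-1$ with mean zero. Put
$$G=\mu^{-1}\gamma(\mu\xi\cdot x)=O_2(\mu^{-1};\mu),\qquad P=\mu^{-2}\Phi(\mu\xi\cdot x)=O_2(\mu^{-2};\mu).$$
Then $z=cG$ and $\nabla G\otimes\nabla G=\xi\otimes\xi+\nabla^2P$. With
$$Y=-c^2\nabla P+(P-\tfrac12G^2)\nabla(c^2),$$
direct differentiation gives
$$\nabla z\otimes\nabla z+\operatorname{sym}\nabla Y-c^2\xi\otimes\xi=(P-\tfrac12G^2)\nabla^2(c^2)+G^2\,\nabla c\otimes\nabla c .$$
The right side is $O_2(d^2\nu^2\mu^{-2};\mu)$, which proves (6). The remaining claims follow from the product rule. ∎

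## 4. Proof of Proposition 3

We prove (2) with $\omega=\varepsilon$. Unused components of $v$ are set to zero. For parts (a) and (b), put
$$\theta=\frac{\log\sigma}\sigma,\qquad d_t=a\theta^{t-1},\qquad D_t=(1-\theta^2)\theta^{2t-2}D .$$
Thus $\sum_{t=1}^TD_t=D-\theta^{2T}D$. Since $d_{t-1}^2\sigma^{-2}=d_t^2/\log^2\sigma$, the following holds for large $\sigma$.

> $(*)$ If $E=O_2(d_{t-1}^2\sigma^{-2};\lambda)$, then $D_t-E$ satisfies the hypotheses of Lemma 6 with $d=d_t$.

### Part (a)

Put $\mu_t=\sigma^{2t}$ and $\nu_t=\sigma\mu_{t-1}$. Starting from $v_0=0$ and $w_0=0$, we construct $v_t,w_t$ for $t\le T$ such that
$$E_t:=Q_B(v_t,w_t)-\sum_{r=1}^tD_r=O_2(d_t^2\sigma^{-2};\mu_t).\tag{8}$$

Assume (8) for $t-1$. By $(*)$ we may apply Lemma 6 to $D_t-E_{t-1}$ with $\lambda=\mu_{t-1}$. We then apply Lemma 7 to every colour with $\mu=\mu_t$. This gives
$$z_t=(z_t^1,\dots,z_t^n)=O_2(d_t/\mu_t;\mu_t),\qquad Y_t=O(d_t^2/\sigma;\sigma\mu_t),$$
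with
$$Q_0(z_t,Y_t)=D_t-E_{t-1}+O_2(d_t^2\sigma^{-2};\mu_t).$$
Set $v_t=v_{t-1}+z_t$ and $w_t=w_{t-1}+Y_t-2z_t\cdot\nabla v_{t-1}$. By (1), claim (8) reduces to
$$z_t\cdot\Big(B+\sum_{r<t}\nabla^2z_r\Big)=O_2(d_t^2\sigma^{-2};\mu_t).\tag{9}$$

Every term in the bracket that is $O(d_t\mu_{t-1};\mu_t)$ contributes within this bound. Since $\theta\sigma\ge1$, this covers the following terms:

* the field $B$, because $a\le d_t\mu_{t-1}$;
* the Hessians $\nabla^2z_r=O(d_r\mu_r;\sigma\mu_r)$ with $r\le t-2$, because $d_r\mu_r\le d_{t-2}\mu_{t-2}\le d_t\mu_{t-1}$;
* the remainder in (7) for $z_{t-1}$, because $d_{t-1}\nu_{t-1}\le d_t\mu_{t-1}$.

Only the principal part of $\nabla^2z_{t-1}^s$ in (7) is left. By (5), its $i$-th summand vanishes wherever $\varphi_{i,s}(\xi_i\cdot\nu_tx)=0$. Every summand of $z_t^s$ contains a factor $b_{j,s}(\nu_tx)$. By Lemma 5(iii), their product is identically zero. This proves (9), and hence (8).

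Take $(v,w)=(v_T,w_T)$. All frequencies are at most $\sigma\mu_T=\sigma^{2T+1}=\Lambda$. The bounds on $v$, $\nabla v$ and $w$ in (2) follow from those on $z_t$ and $Y_t$. Finally,
$$\nabla^2v=O(d_T\mu_T;\Lambda)=O(a\sigma^{T+1+\varepsilon};\Lambda),$$
$$Q_B(v,w)-D=E_T-\theta^{2T}D=O(a^2\sigma^{-2T+\varepsilon};\Lambda).$$

### Part (b)

Identify $\mathbb R^{2Tn}$ with $(\mathbb C^n)^T$, and put $\nu_t=\sigma^{t+2}$. In round $t$ we construct a map $z_t$ with values in the $t$-th copy of $\mathbb C^n$, a vector field $Y_t$, and errors
$$E_t=O(d_t^2\sigma^{-2};\nu_t),\qquad F_t=O(d_{t+1}^2\sigma^{-2};\nu_{t+1}).\tag{10}$$
We start with $E_0=F_0=F_{-1}=0$.

By $(*)$ we may apply Lemma 6 to $D_t-E_{t-1}-F_{t-2}$ with $\lambda=\nu_{t-1}$. Let $c_{j,s}$ and $Y_t$ be its output, and put
$$z_t^s=\nu_{t+1}^{-1}\sum_jc_{j,s}\exp(\mathrm i\,\nu_{t+1}\xi_j\cdot x)\in\mathbb C .$$
Then $z_t=O(d_t/\nu_{t+1};\nu_{t+1})$. By Lemma 5(ii),
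$$\nabla z_t^T\nabla z_t=\sum_{j,s}\Big(c_{j,s}^2\,\xi_j\otimes\xi_j+\nu_{t+1}^{-2}\,\nabla c_{j,s}\otimes\nabla c_{j,s}\Big).$$
Hence
$$Q_0(z_t,Y_t)=D_t-E_{t-1}-F_{t-2}+E_t$$
with $E_t$ as in (10). Put $F_t=-2z_t\cdot B$. It satisfies (10), because
$$a\,d_t/\nu_{t+1}\le d_t^2\sigma^{-4}\le d_{t+1}^2\sigma^{-2}.$$

Take $v=\sum_tz_t$ and $w=\sum_tY_t$, and note that $\Lambda=\sigma^{T+4}\ge\nu_{T+1}$. The $z_t$ take values in orthogonal subspaces, so
$$Q_B(v,w)-D=E_T+F_{T-1}+F_T-\theta^{2T}D=O(a^2\sigma^{-2T+\varepsilon};\Lambda).$$
Also $\nabla^2z_t=O(d_t\nu_{t+1};\Lambda)$, and $d_t\nu_{t+1}=a\sigma^4(\log\sigma)^{t-1}$. The other bounds in (2) are immediate.

### Part (c)

Apply Lemma 6 once to $D$, with $d=a$ and $\lambda=1$. Start from $v_0=0$ and $w_0=Y$. Split the colours into $T$ groups, each of size at most $k$.

For the $t$-th group, apply Lemma 7 with $\mu=\mu_t=\sigma^{2t}$, and place the resulting functions in distinct coordinates of $\mathbb R^k$. Add this map $z_t=O_2(a/\mu_t;\mu_t)$, together with the fields $Y^s$ of the group, by means of (1).

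Since $B+\nabla^2v_{t-1}=O(a\mu_{t-1};\mu_t)$, the last term in (1) is $O_2(a^2\sigma^{-2};\mu_t)$. With $\Lambda=\sigma^{2T+1}$, equations (4) and (6) now give
$$Q_B(v_T,w_T)-D=O(a^2\sigma^{-2};\Lambda),\qquad\nabla^2v_T=O(a\sigma^{2T};\Lambda).$$
The other bounds follow as in part (a). ∎

## 5. Proof of Proposition 4

### 5.1. Setup

By the Nash–Kuiper theorem it suffices to approximate a given $C^1$ isometric immersion $u_*$ in the $C^1$ norm. This also covers embeddings, since they form an open set in $C^1(M)$.

Let $\widehat M$ be $M$ if $\partial M=\emptyset$, and the double of $M$ otherwise. Extend $g$ and $u_*$ to $\widehat M$ with the same regularity, and embed $\widehat M$ smoothly in a Euclidean space. Let $|\cdot|_g$ denote the operator norm of a quadratic form with respect to $g$.

Choose charts $V_1',\dots,V_m'$, each relatively compact in a larger chart, open sets $V_i\Subset V_i'$ covering $M$, and $\varepsilon_0\in(0,1)$, so that the following hold on each $V_i'$.

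* **(C1)** If $|S-g|_g\le3\varepsilon_0$, then $f_j(S)\ge1/2$ for all $j$.
* **(C2)** All matrices within $2\varepsilon_0$ of a value of $\nabla u_*$ lie in a fixed closed ball of injective matrices. Near this ball, the orthogonal complement of the range has a smooth orthonormal frame.

To obtain these, take small charts centred at points of $M$, with $g=\sum_j\xi_j\otimes\xi_j$ at the centre. Derivatives are measured in these charts. Let $\Omega_r$ be the open $r$-neighbourhood of $M$ in $\widehat M$, and fix $r_1$ with $\Omega_{r_1}\Subset\bigcup V_i$.

Fix $J$ with
$$\alpha<\frac1{1+2J}<\min\Big\{\frac p{p+q},\frac\kappa2\Big\}.$$
Then $2pJ>q$ and $\kappa(J+\frac12)>1$. Fix an integer $L$ with
$$(2pJ-q)L\ge2m(p+q)+2.\tag{11}$$
Write $K=\sigma^{2p}$ and $\Lambda=\sigma^{p+q}=K^\beta$, where $\beta=(p+q)/(2p)$.

A smooth map $u$ is a *$(\delta,\varepsilon)$-subsolution* if there is a continuous function $\rho$ with
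$$\delta\le\rho\le4\delta,\qquad|g-u^*e-\rho g|_g\le\varepsilon\rho .$$

### 5.2. One global stage

**Lemma 8.** *There are constants $C_*,\sigma_*$ with the following property. Let $\sigma\ge\sigma_*$, $0<\delta\le\sigma^{-C_*}$, $0\le\varepsilon\le\varepsilon_0/2$ and $\Gamma\ge1$. Put*
$$\delta_+=\delta K^{-L},\qquad\ell=\frac{\delta^{J+1/2}}{\sigma\Gamma},$$
*and let $C_*\ell<r\le r_1$. Let $u$ be a $(\delta,\varepsilon)$-subsolution on $\Omega_r$ with*
$$\|u-u_*\|_{C^1}\le\varepsilon_0,\qquad\|u\|_{C^2}\le\Gamma\delta^{-J}.$$
*Then on $\Omega=\Omega_{r-C_*\ell}$ there is a $(\delta_+,\varepsilon+C_*\sigma^{-\omega})$-subsolution $u_+$ with*
$$\|u_+-u\|_{C^1}\le C_*\delta^{1/2},\qquad\|u_+\|_{C^2}\le\Gamma\delta_+^{-J}.$$

*Proof.* Since $\kappa(J+\frac12)>1$, a large $C_*$ ensures
$$\delta^{1/2}\Lambda^2\le(\sigma K)^{-1},\qquad\ell^\kappa\le\delta_+/\sigma.\tag{12}$$

**Step 1: mollification.** Let $S$ be a function or a covariant tensor field. Pull it back by the nearest-point projection onto $\widehat M$, convolve with a nonnegative radial mollifier $\phi_\ell$, and restrict to $\Omega$. Call the result $\bar S$. This operation preserves inequalities between quadratic forms.

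We use the standard mollification bounds, including the commutator estimate of [CDS]:
$$(FG)*\phi_\ell-(F*\phi_\ell)(G*\phi_\ell)=O(\ell^2\|F\|_{C^1}\|G\|_{C^1};1/\ell).$$
Since $\ell\|u\|_{C^2}\le\delta^{1/2}/\sigma$, they give
$$\|\bar u-u\|_{C^1}\le C\delta^{1/2},\qquad\nabla^2\bar u=O(\delta^{1/2}/\ell;1/\ell),\qquad\overline{u^*e}-\bar u^*e=O(\delta\sigma^{-2};1/\ell),$$
$$\bar g=O(1;1/\ell),\qquad|\bar g-g|\le C\ell^\kappa,\qquad|\overline{\rho g}-\bar\rho g|\le C\delta\ell^{\min(\kappa,1)}.$$
Moreover $\delta\le\bar\rho\le4\delta$, and both $\bar\rho$ and $\overline{g-u^*e}$ are $O(\delta;1/\ell)$. The form $\overline{g-u^*e}$ lies between $(1-\varepsilon)\overline{\rho g}$ and $(1+\varepsilon)\overline{\rho g}$. Therefore
$$\bar g-\bar u^*e=\bar\rho(\bar g+h_0),\qquad|h_0|_g\le\varepsilon+C/\sigma,\qquad h_0=O(1;1/\ell).$$

For the rest of this proof, a *state* is a smooth triple $(u,\rho,h)$ on $\Omega$ with
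$$\bar g-u^*e=\rho(\bar g+h),\qquad\delta_+\le\rho\le4\delta,\qquad|h|_g\le\varepsilon_0,\qquad\|u-u_*\|_{C^1}\le2\varepsilon_0 .$$
A state *has frequency $\lambda$* at a point if $\lambda\ge1/\ell$ and, at that point,
$$\rho^{1/2}\lambda\ge1,\qquad\rho=O(\rho;\lambda),\qquad h=O(1;\lambda),\qquad\nabla^2u=O(\rho^{1/2}\lambda;\lambda).$$
This property persists when $\lambda$ increases. Because $\rho^{1/2}\lambda\ge1$, it is independent of the chart up to constants. The state $(\bar u,\bar\rho,h_0)$ has frequency $1/\ell$ everywhere.

We will modify this state $mL$ times. Each modification increases $|h|_g$ by at most $C\sigma^{-\omega}$ and changes $u$ by at most $C\delta^{1/2}$ in $C^1$. So for large $\sigma$, the last two conditions in the definition of a state hold throughout.

**Step 2: a local modification.** Let $W\subset V_i'$ be open. Let $\zeta\in C_c^\infty(W;[0,1])$ be one of finitely many fixed cutoffs, and let $\tau\ge\delta_+$ be a constant. Suppose that on
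$$U=\Omega\cap W\cap\{\rho>2\tau\}$$
we have $\rho\le4K\tau$, and the state has a constant frequency $\lambda$.

Fix a smooth $\eta:\mathbb R\to[0,1]$ that equals $0$ on $(-\infty,3]$ and $1$ on $[4,\infty)$. Put
$$\chi=\zeta\,\eta(\rho/\tau),\qquad\rho'=(1-\chi^2)\rho+\chi^2\tau,\qquad\lambda'=\lambda\Lambda .$$
The support of $\chi$ in $\Omega$ is contained in $U$. We construct a state $(u',\rho',h')$ that agrees with the old one off this support and has frequency $\lambda'$ on $U$. All estimates in this step are on $U$.

*The model problem.* Put
$$a^2=\rho-\tau\in[\rho/2,\rho],\qquad D=a^2\bar g+\rho h .$$
Then $D=O(a^2;\lambda)$, and $f_j(D)\ge a^2/2$ by (C1).

Let $\mathcal N=(\mathcal N_1,\dots,\mathcal N_k)$ be the normal frame of $u$ given by (C2). Put
$$\mathcal T=\tfrac12\nabla u\,(\nabla u^T\nabla u)^{-1},\qquad B^s=\langle\mathcal N_s,\nabla^2u\rangle .$$
The fields $\mathcal N$ and $\mathcal T$ are smooth functions of $\nabla u$. Hence they are $O(1;\lambda)$, while $\nabla\mathcal N$, $\nabla\mathcal T$ and $B$ are $O(a\lambda;\lambda)$.

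In the variable $\lambda x$, the fields $D$ and $B/\lambda$ are model data. Apply (2), return to the variable $x$, and divide the resulting fields by $\lambda$. Using $a^2\le4K\tau$, we obtain $v,w$ with
$$\begin{gathered}v=O\Big(\frac a{\sigma\lambda};\lambda'\Big),\qquad\nabla v=O(a;\lambda'),\qquad\nabla^2v=O(a\lambda\sigma^q;\lambda'),\\ w=O\Big(\frac{a^2}{\sigma\lambda};\lambda'\Big),\qquad Q_B(v,w)-D=O(\tau\sigma^{-\omega};\lambda').\end{gathered}\tag{13}$$

*The cutoff.* By (12), $\lambda\ge(4\delta)^{-1/2}\ge K$, so $\lambda\tau/\rho\ge1/4$. Also, the derivatives of $\eta(\rho/\tau)$ vanish unless $\rho\le4\tau$. These two facts give $\nabla\chi=O(\lambda\tau/\rho;\lambda)$. Since $\rho'\ge\max\{\tau,(1-\chi)\rho\}$, it follows that
$$\nabla\chi=O(\lambda\rho'/\rho;\lambda),\qquad1-\chi=O(\rho'/\rho;\lambda),\qquad\rho'=O(\rho';\lambda).\tag{14}$$

The fields $\tilde v=\chi v$ and $\tilde w=\chi^2w$ satisfy the first four bounds in (13). Moreover,
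$$\begin{aligned}Q_B(\tilde v,\tilde w)-\chi^2Q_B(v,w)={}&2\chi\operatorname{sym}\big(\nabla\chi\otimes(v\cdot\nabla v+w)\big)\\&+|v|^2\,\nabla\chi\otimes\nabla\chi-2\chi(1-\chi)\,v\cdot B .\end{aligned}$$
By (13) and (14), the right side is $O(\rho'/\sigma;\lambda')$. Hence
$$Q_B(\tilde v,\tilde w)=\chi^2D+O(\rho'\sigma^{-\omega};\lambda').\tag{15}$$

*The new map.* Put $u'=u+\mathcal N\tilde v+\mathcal T\tilde w$. Then $\nabla u'=\nabla u+\mathcal N\nabla\tilde v+R$, where
$$R=\sum_s\tilde v^s\nabla\mathcal N_s+\mathcal T\nabla\tilde w+\sum_j\tilde w^j\nabla\mathcal T_j=O(a^2\Lambda;\lambda').$$
In particular $\|u'-u\|_{C^1}\le C\delta^{1/2}$, by (12). We have the identities
$$\nabla u^T\mathcal N=0,\qquad\mathcal N^T\mathcal N=I,\qquad\nabla u^T\mathcal T=\tfrac12I,\qquad\nabla u^T\nabla\mathcal N_s=-B^s .$$
They give
$$\begin{aligned}u'^*e-u^*e-Q_B(\tilde v,\tilde w)&=2\operatorname{sym}\Big(\sum_j\tilde w^j\nabla u^T\nabla\mathcal T_j+\nabla\tilde v^T\mathcal N^TR\Big)+R^TR\\&=O(a^3\Lambda^2;\lambda').\end{aligned}$$
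By (12), $a^3\Lambda^2\le8\tau/\sigma$. Combining this with (15), we get $\bar g-u'^*e=\rho'(\bar g+h')$ with
$$h'=\frac{(1-\chi^2)\rho}{\rho'}\,h+O(\sigma^{-\omega};\lambda').$$
Thus $|h'|_g\le|h|_g+C\sigma^{-\omega}$, and $h'=O(1;\lambda')$ by (14).

Finally,
$$\nabla^2u'=O(a\lambda\sigma^q+a^2\lambda\Lambda^2;\lambda')=O(\rho^{1/2}\lambda\sigma^q;\lambda').$$
Since $\rho\le4K\rho'$, we have $\rho^{1/2}\lambda\sigma^q\le2(\rho')^{1/2}\lambda'$. This gives the required Hessian bound, and also $(\rho')^{1/2}\lambda'\ge1$ for large $\sigma$. So the new state has frequency $\lambda'$ on $U$.

**Step 3: sweeping one chart.** Call a state *$A$-adapted* if it has frequency $A(4\delta/\rho(x))^\beta$ at every $x\in\Omega$. We claim that $L$ modifications turn an $A$-adapted state into a $2^\beta\Lambda^2A$-adapted state with $\rho\le4\delta_+$ on $\Omega\cap V_i$, without increasing $\rho$ anywhere.

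Fix open sets $V_i'=W_0\Supset W_1\Supset\dots\Supset W_L=V_i$, and cutoffs $\zeta_l\in C_c^\infty(W_{l-1};[0,1])$ that equal $1$ on $W_l$. For $l=1,\dots,L$, apply Step 2 with
$$W=W_{l-1},\qquad\zeta=\zeta_l,\qquad\tau=\tau_l=\delta K^{-l},\qquad\lambda=\lambda_l=2^\beta A\Lambda^l .$$
Let $U_l$ be the corresponding set $U$. We check the two hypotheses of Step 2.

First, before modification $l$ we have $\rho\le4\tau_{l-1}$ on $\Omega\cap W_{l-1}$. This holds for $l=1$. At a point of $\Omega\cap W_l$, either $\rho\le4\tau_l$ already, or $\chi=1$ and $\rho'=\tau_l$. Since $\rho'\le\rho$, the bound propagates.

Second, the state has frequency $\lambda_l$ on $U_l$. A point of $U_l$ that lies in no earlier $U_{l'}$ has frequency $A(4\delta/\rho)^\beta\le\lambda_l$, because $\rho>2\tau_l$. A point that last belonged to $U_{l'}$, with $l'<l$, has frequency $\lambda_{l'+1}\le\lambda_l$.

At the end, a point that last belonged to $U_l$ satisfies $\rho\le4\tau_{l-1}$. Its frequency is therefore
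$$\lambda_{l+1}=2^\beta\Lambda^2A\,\Lambda^{l-1}\le2^\beta\Lambda^2A\,(4\delta/\rho)^\beta .$$
Near every other point the state is unchanged. This proves the claim.

**Step 4: all charts.** The mollified state is $\ell^{-1}$-adapted. Apply Step 3 for $i=1,\dots,m$. The final state $(u_+,\rho,h)$ satisfies $\delta_+\le\rho\le4\delta_+$ on all of $\Omega$. By (11),
$$|\nabla^2u_+|\le C\delta_+^{1/2}\ell^{-1}\Lambda^{2m+L}=C\,\Gamma\delta^{-J}\sigma^{1+2m(p+q)+qL}\le\frac C\sigma\,\Gamma\delta_+^{-J}.$$
Since $\|u_+\|_{C^1}$ is bounded, this gives the $C^2$ estimate for large $\sigma$. The $C^1$ estimate follows by summing over the modifications. Finally,
$$g-u_+^*e-\rho g=\rho h+(1-\rho)(g-\bar g).$$
By (12), its norm is at most $(\varepsilon+C\sigma^{-\omega})\rho$. ∎

### 5.3. Iteration

Let $\sigma_0\ge\sigma_*$ be a large integer, and put
$$\sigma_i=2^i\sigma_0,\qquad\delta_0=\sigma_0^{-C_*},\qquad\delta_{i+1}=\delta_i\sigma_i^{-2pL}.$$
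If $\sigma_0$ is large, then $\delta_i\le\sigma_i^{-C_*}$ for all $i$. Moreover, $\sum\sigma_i^{-\omega}$ and $\sum\delta_i^{1/2}$ tend to $0$ as $\sigma_0\to\infty$.

The map $(1-\delta_0)^{1/2}u_*$ has defect exactly $\delta_0g$ on $M$. Hence a sufficiently close smooth $C^1$-approximation $u_0$ of it is a $(\delta_0,\varepsilon_0/4)$-subsolution on some $\Omega_{r_0}$ with $r_0\le r_1$. It also satisfies $\|u_0-u_*\|_{C^1}\le C\delta_0$. Choose $\Gamma\ge1$ so large that
$$\|u_0\|_{C^2}\le\Gamma,\qquad\sum_iC_*\frac{\delta_i^{J+1/2}}{\sigma_i\Gamma}<r_0 .$$

For large $\sigma_0$, Lemma 8 can now be applied indefinitely. It produces maps $u_i$, each defined near $M$, with
$$\|u_{i+1}-u_i\|_{C^1(M)}\le C_*\delta_i^{1/2},\qquad\|u_i\|_{C^2(M)}\le\Gamma\delta_i^{-J},\qquad|g-u_i^*e|_g\le8\delta_i .$$
By interpolation,
$$\|u_{i+1}-u_i\|_{C^{1,\alpha}(M)}\le C\,\Gamma^\alpha\,\delta_i^{(1-\alpha(1+2J))/2}\,\sigma_i^{2pLJ\alpha}.$$
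The exponent of $\delta_i$ is positive. The sequence $\delta_i$ decays faster than any exponential, while $\sigma_i$ grows exponentially, so the right side is summable.

Thus $u_i$ converges in $C^{1,\alpha}(M)$ to an isometric immersion $u$. It satisfies $\|u-u_*\|_{C^1}\le C\sum\delta_i^{1/2}$, which is arbitrarily small for large $\sigma_0$. This proves Proposition 4, and with it Theorem 1. ∎
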